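\documentclass[british,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newcommand{\No}{\mathbf{No}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Ub}{\mathbb{U}}
\newcommand{\OM}{\Rb\langle\!\langle T\rangle\!\rangle}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\wf}{\mathfrak{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ER}{\mathrm{ER}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
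\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[prop]{Fact}
\numberwithin{equation}{section}

\title{O-minimality and an identity theorem for omega-series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the surreal exponential field is o-minimal when expanded by the functions defined by all omega-series, restricted to half-lines. This confirms a conjecture of Berarducci and Mantova, with no restriction on the length, depth or height of the series. The omega-series form an elementary substructure. The main step is an identity theorem for functions built from omega-series and surreal parameters.
\end{abstract}

\maketitle

\section{Introduction}

A transseries is both a number and a function. The model theory of transseries as numbers, with their derivation, is well understood~\cite{ADH}. This paper is about their tameness as functions.

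Let $\No$ be the exponential field of surreal numbers, viewed as a Hahn field with set-sized supports. Fix a \textbf{log-atomic} number $T$, that is, one whose iterated logarithms are all infinite monomials. The field $\OM$ of \textbf{omega-series} is the least subfield of $\No$ that contains $\Rb$ and $T$ and is closed under $\exp$, $\log$ and infinite sums. It is a proper class. It contains the LE-series and the EL-series, and series such as
\begin{equation}\label{examples}
\sum_{n\ge1} e^{-T^n},\qquad \sum_{n\ge0}\log^{\circ n}(T),\qquad \sum_{n\ge0}\frac{1}{\exp^{\circ n}(T)}.
\end{equation}

Berarducci and Mantova~\cite{BM19} showed that each $f\in\OM$ defines a function $x\mapsto f(x)$ on $\No^{>\Rb}$, by substituting $x$ for $T$. In the introduction to that paper they conjectured that these functions have a good model theory, and proposed that their restrictions to half-lines generate an o-minimal structure. Some restriction is necessary, since $\No^{>\Rb}$ is not an interval. Mantova~\cite{Man} has since proved that each of these functions is monotonic and satisfies a Taylor approximation theorem. We use both results to prove the conjecture.

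\begin{mainthm}[O-minimality]\label{omin}
The expansion of $(\No,+,\cdot,<,\exp)$ by the restrictions $f|_{[a,+\infty)}$, for all $f\in\OM$ and all $a>\Rb$, is o-minimal.
\end{mainthm}

Thus cell decomposition holds, and the number of isolated solutions of a system of equations in omega-series is bounded independently of its parameters. The mean value and convexity properties asked for in~\cite{Man} are elementary special cases. The theorem is also not tied to $\No$.

\begin{maincor}\label{elementary}
Let $\Ub\subseteq\No$ be a subfield containing $\Rb$ and closed under truncation, $\exp$, $\log$ and infinite sums, for instance $\Ub=\OM$. With the endpoints $a$ taken in $\Ub$, it is an elementary substructure of the structure in Theorem~\ref{omin}.
\end{maincor}

Most of the work goes into the following statement about one variable. The extraction of simple zeros is defined in Section~\ref{prelim}.

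\begin{mainthm}[Identity theorem]\label{identity}
Fix $a>\Rb$. Let $\tau(y)$ be built from surreal constants using the field operations, $\exp$, $\log$, omega-series applied to arguments at least $a$, and the extraction of simple zeros. Suppose that $\tau$ is defined on a closed interval. Then $\tau$ either vanishes on the whole interval, or has finitely many zeros there and changes sign only at its zeros.
\end{mainthm}

The proof has three parts. First we rebuild a field of surreal numbers, one series at a time, as a field of germs of functions. Asymptotic estimates dictate every step, with one exception: two expressions may have the same infinite expansion, and then we must show that they are the same function.

The second part settles this in one variable. Near a given cut, an omega-series splits into a uniformly analytic part and a tower of exponential layers, and we remove the top layer by expanding in blocks. The last series in~\eqref{examples} has no top layer. For series of this kind the Taylor series need not be summable for any non-zero increment in $\OM$, as observed in~\cite{BM19}. We treat them by comparing all their truncations at once, and here the approximate Taylor theorem of~\cite{Man} is indispensable.

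Finally, an identity in one variable can be tested at a single generic point. This transfers Theorem~\ref{identity} to ultrapowers and gives Theorem~\ref{omin}.

The o-minimality of $(\No,\exp)$ is due to Wilkie~\cite{Wil} and to van den Dries and Ehrlich~\cite{DE}. The closest earlier results on formal series as functions are those of Lipshitz and Robinson~\cite{LR} and of Cluckers, Lipshitz and Robinson~\cite{CLR}, which concern ordinary power series over non-archimedean fields. Over $\Rb$, quasianalyticity leads to o-minimality in~\cite{DS,RSW,RS}. Our construction adapts the truncation closed embeddings of Mourgues and Ressayre~\cite{MR,Res}, as used and developed in~\cite{DMM,Dri,Fre}. The description of cuts follows van der Hoeven~\cite{Hoe}.

Two questions are not addressed here: whether the unrestricted functions generate a weakly o-minimal structure, and whether Theorem~\ref{omin} extends to hyperseries.

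\tableofcontents

\section{Some preliminaries}\label{prelim}

We use $\preceq$, $\prec$, $\asymp$, $\sim$ and $f^\dagger=f'/f$ as in~\cite{Man}, and write $\ell_n=\log^{\circ n}$ for $n\in\Zb$. We also use the exponential rank $\ER$. Unless $f$ is $0$ or some $\ell_n(T)$, the logarithms of the monomials of $f$ have smaller rank than $f$. Truncation does not increase the rank.

A \textbf{segment} of a series is the sum of its terms over a convex set of monomials, and a \textbf{truncation} is an initial segment. The \textbf{length} of a series is the order type of its support.

The letter $\Delta$ denotes a non-trivial convex subgroup of the monomials of $\No$. Let $\Oc_\Delta$ be its convex hull, a valuation ring. We speak of its \textbf{units}, and call the elements of its maximal ideal \textbf{tiny}. Let $k_\Delta$ be the field of series supported in $\Delta$, and let $\pi_\Delta\colon\Oc_\Delta\to k_\Delta$ delete the tiny terms. The \textbf{blocks} of a series are its segments over the cosets of $\Delta$. A block of a product is a finite sum of products of blocks.

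Two numbers $x,y>\Rb$ have the same \textbf{level} if $\ell_n(x)\sim\ell_n(y)$ for some $n$. They lie in the same \textbf{exp-class} if each is bounded by an iterated exponential of the other. The monomials that lie below a given level, together with their inverses, form a convex group, which we call the \textbf{group below} that level. For an exp-class $C$, let $\Delta_C$ be the convex group generated by the monomials in $C$.

Every positive infinite omega-series has the level of some $\ell_{-h}(T)$, with $h\in\Zb$. The \textbf{height} of $f\in\OM$ is the least $h\in\Nb$ such that the support of $f$ lies in the group below the level of $\ell_{-h-1}(T)$. It is $\infty$ if there is no such $h$.

\begin{fact}[\cite{BM18}]\label{surreal}
Every level contains exactly one log-atomic number. For each $x>\Rb$ there are $n$ and a log-atomic $\lambda$ with $\ell_n(x)-\lambda\prec1$. Moreover, $\No$ satisfies axiom T4: if $\mf_0,\mf_1,\dots$ are monomials and $r_{i+1}\mf_{i+1}$ is a term of $\log\mf_i$ for every $i$, then for all large $i$ it is the last term and $r_{i+1}=\pm1$.
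\end{fact}

For a monomial $\mf$ of $\OM$, put $\df_\mf=1+(\log\mf)^2$. Since infinitesimals have infinitesimal derivatives,
\begin{equation}\label{derivatives}
\mf^\dagger\preceq\df_\mf,\qquad\text{and}\qquad f\preceq\mf\ \text{ implies }\ f^{(k)}\preceq\mf\,\df_\mf^k .
\end{equation}
By induction on $\ER$, the omega-series supported in a convex group of monomials containing $T$ are closed under derivation.

\begin{fact}\label{taylor}
Let $f\in\OM$, $x>\Rb$ and $\delta\prec x$.
\begin{enumerate}
\item The function $f$ is monotonic, in the direction given by the sign of $f'$.
\item Let $\nf\succ f$ be a monomial other than $T^k$ for $k\in\Nb$. If $\nf^\dagger(x)\delta\preceq1$, then for every $n$,
\[ f(x+\delta)-\sum_{k<n}\frac{f^{(k)}(x)}{k!}\delta^k\preceq\nf^{(n)}(x)\delta^n. \]
\item Suppose that $\mf^\dagger(x)\delta\prec1$ for every monomial $\mf$ of $f$, and let $f=\sum_Jf_J$ be a partition into segments. Then the family $(f_J^{(k)}(x)\delta^k/k!)_{J,k}$ is summable, with sum $f(x+\delta)$.
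\end{enumerate}
\end{fact}

Item (1) is the monotonicity theorem of~\cite{Man}. Item (2) is the Taylor approximation theorem of~\cite{Man}, applied to $\nf+f$ and to $\nf$. For a single segment, (3) is given by~\cite[Theorems 2 and 3]{BagM} and the remark there on surreal arguments. The general case follows. Indeed, a sequence witnessing non-summability would have $k$ unbounded and would involve countably many $J$. It would then witness non-summability for $\sum_J\theta_Jf_J$, with generic real numbers $\theta_J$.

\begin{fact}[\cite{Neu,Hig,MR}]\label{sums}
Products of summable families are summable. Let $(\eps_j)$ be a summable family of infinitesimals. Then any family of real multiples of the distinct finite products of the $\eps_j$ is summable. So is the full expansion of $\sum_iu_i(\sum_j\eps_j)^{n_i}$, for any summable family $(u_i)$ and any $n_i\in\Nb$.

For series $b,c$ and a monomial $\nf$, the part of $bc$ consisting of the terms $\preceq\nf$ is a finite sum of products $b_ic_i\preceq\nf$ of segments of $b$ and $c$.
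\end{fact}

\subsection*{Terms}
A formula mentions only finitely many functions. So we fix $a>\Rb$ and a \emph{set} $\Fb\subseteq\OM$. We take $\Fb$ to be a field containing $\Rb$ and $T$, closed under truncation, derivation, $\exp$, $\log$ and composition with the $\ell_n$. Call $x$ \textbf{large} if $x>\ell_n(a)$ for some $n$.

A \textbf{node} is an operation $x\mapsto f(x)$ with $f\in\Fb$, defined on the large numbers. The \textbf{explicit operations} are the field operations, $\exp$, $\log$ and the nodes. They have \textbf{depth} $0$. A \textbf{term} is a composition of operations, with surreal parameters, and its depth is the largest depth of these operations.

Each term $P(c,z)$ of depth $e$ gives a \textbf{root operation} of depth $e+1$, with arguments $(c,z_-,z_+)$. It is defined when $P(c,\cdot)$ is defined on $[z_-,z_+]$, has positive derivative there, changes sign and has a unique zero. Its value is that zero. Derivatives of terms are computed by the usual rules, and are terms of no larger depth.

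We prove Theorem~\ref{identity} for all terms, by induction on the depth. \emph{Until the end of Section~\ref{sec-identity}, we fix $d$, all terms have depth at most $d$, and Theorem~\ref{identity} and Proposition~\ref{cut} are assumed for smaller depth.} In particular, terms of depth less than $d$ have the intermediate value property. They are also increasing on intervals where their derivative is positive: otherwise some $\tau-\tau(y_0)$ would have two consecutive zeros, and pass from negative to positive at both.

\begin{defn}
An operation is \textbf{$\Delta$-tame} at a point of its domain if its arguments lie in $\Oc_\Delta$ and the relevant condition below holds.
\begin{itemize}
\item The argument of an inverse or a logarithm is a unit.
\item The value of an exponential is a unit.
\item For a node $f(x)$, the number $\mf(x)$ is a unit for every monomial $\mf$ of $f$.
\item For a root $\zeta$, the term $P$ is tame at $(c,\zeta)$, and $\partial_zP(c,\zeta)$ and $\zeta-z_\pm$ are units.
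\end{itemize}
A term is tame at a point if all its operations are.
\end{defn}

In the next lemma the tuple $c$ includes the parameters. The intervals of the root operations may have to be shrunk for the term to be defined at the nearby points. This does not alter its value at those of the points where it was already defined.

\begin{lem}\label{tame}
Let $\tau$ be $\Delta$-tame at $c$, and write $\pi=\pi_\Delta$.
\begin{enumerate}
\item The term $\tau$ and its derivatives are tame at $\pi c$, with values in $k_\Delta$. For tiny $\delta$, the value $\tau(\pi c+\delta)$ is the sum of the Taylor series. In particular $\pi\tau(c)=\tau(\pi c)$.
\item For each $n$ there is $\cf\in\Delta$ such that, for $|\delta|\le1/\cf$, the term is tame at $c+\delta$ and differs from its Taylor polynomial of degree less than $n$ by at most $\cf|\delta|^n$.
\item If some monomials of the nodes take tiny values instead of unit values, then $\pi\tau(c)$ is the value at $\pi c$ of the term obtained by deleting them.
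\end{enumerate}
\end{lem}
\begin{proof}
The statements are clear for the field operations, $\exp$ and $\log$, and they are preserved by composition.

Let $f(x)$ be a tame node. All the $\df_\mf(x)$ lie in $\Oc_\Delta$, so Fact~\ref{taylor}(3) applies to tiny increments, both for $f$ and for its monomials. Induction on $\ER$ shows that $f(x)\in k_\Delta$ when $x\in k_\Delta$. This proves (1). Item (3) follows because $\pi$ commutes with sums. The estimate in (2) is Fact~\ref{taylor}(2). Tameness near $x$ is automatic if $\Oc_\Delta$ is closed under $\exp$. Otherwise one $\cf\in\Delta$ bounds all the $\df_\mf(x)$, and $\mf(x+\delta)\sim\mf(x)$ for $|\delta|\le\cf^{-2}$.

For a root, apply (2) to $P$ and $\partial_zP$. By the intermediate value property in smaller depth, the zero persists and varies in a Lipschitz way. Implicit differentiation then gives (2). The formal implicit function theorem and the uniqueness of the zero give (1) and (3).
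\end{proof}

\section{Realising series as germs}

A \textbf{frame} is a class $X$ with a base point $o$ and a filter of subclasses $U\ni o$. A property holds \textbf{eventually} if it holds on some $U$. We consider germs of functions $X\to\No$ along the filter.

Let $B\supseteq\Rb$ be a truncation closed subring of $\No$, and a set. Let $b\mapsto\tilde b$ be an $\Rb$-algebra homomorphism from $B$ to the germs, with $\tilde b(o)=b$. An operation with arguments in $B$ is \textbf{verified} if its value lies in $B$ and has as its germ the operation applied to the germs of the arguments. We call $B$ \textbf{realised} if positive elements have eventually positive germs, and the inverse and the logarithm of every monomial in $B$ are verified.

A \textbf{chart} is a family of large log-atomic numbers $\lambda$, called \textbf{centres}, with heights $h(\lambda)\in\Nb\cup\{\infty\}$. It \textbf{allows} the nodes $f(\lambda+\eps)$ with $\eps\preceq1$ and $f$ of height at most $h(\lambda)$, and the terms that use only such nodes. In the \textbf{full chart}, every large log-atomic number is a centre of infinite height. This chart allows all nodes, since $f(x)=(f\circ\ell_{-n})(\ell_n(x))$.

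We work with a fixed chart and with allowed terms. We always assume that $f(\lambda)$ is verified for every $f\in\Fb$ and every centre $\lambda\in B$.

\begin{defn}
Let $B$ be a truncation closed field, closed under the explicit operations. Let $\bar B$ be the closure of $B\cap k_\Delta$ in $k_\Delta$. Suppose that $s\in\bar B\setminus B$ is a simple zero of a term of depth at most $e$ with parameters in $B\cap k_\Delta$. Suppose also that the term is $\Delta$-tame at $s$, and that its root operations take values in $\bar B$ there. Then $s$ is a \textbf{Newton limit} of depth $e$.

Let $A$ be a truncation closed field that is a set, contains $\Rb$ and $a$, and is closed under the explicit operations. It is \textbf{$e$-closed} if it has no Newton limit of depth $e$, for any $\Delta$. For the full chart, it is \textbf{closed} if it contains every number that is the only zero of a term over $A$ defined on an interval with endpoints in $A$.
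\end{defn}

Every set lies in a closed field, and a union of a chain of closed fields is closed. By Lemma~\ref{tame}(2), the tame explicit operations preserve $\bar B$.

\begin{lem}\label{certificate}
Suppose that all explicit operations are verified in $B$, and that $\Delta\cap B$ is cofinal in $\Delta$. Let $\tau$ be $\Delta$-tame at $c\in\bar B^n$, with its roots in $\bar B$. Let $J\ni\tau(c)$ be an open interval with endpoints in $B\cap k_\Delta$. There are a box $Q$ around $c$ and small intervals for the roots, all with endpoints in $B\cap k_\Delta$, such that eventually $\tau$ is defined on $\tilde Q$ and takes values in $\tilde J$. This conclusion follows from finitely many inequalities between explicit terms in the endpoints, all true at $o$.
\end{lem}
\begin{proof}
We use induction on the depth, and then on the term. An explicit operation is continuous on $k_\Delta$ at tame points. It takes its extreme values on a small box at the vertices, by Fact~\ref{taylor}(1) in the case of a node, and those values are verified.

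Now let $\zeta$ be a zero of $P(c,\cdot)$ with $\partial_zP(c,\zeta)>0$. By induction there is a box $Q\times[z_-,z_+]$ around $(c,\zeta)$ on which eventually $P$ is defined and $\partial_zP>\tilde\nf$, for some $\nf\in\Delta\cap B$. We may take $[z_-,z_+]\subseteq J$. Again by induction, there is a much smaller box on which $|P|$ is less than $\tilde\nf$ times the distance of that box from $z_\pm$. Since $P-\tilde\nf z$ is increasing in $z$, the term $P$ changes sign on $[z_-,z_+]$ and has exactly one zero there.
\end{proof}

We say that the resulting roots are \textbf{certified}. The proof shows that a Newton limit of depth less than $d$ is the value of a certified root operation. By the lemma and Lemma~\ref{tame}(2), a Newton limit of depth $d$ is the only zero of a term on an interval over $B$. So closed fields are $d$-closed.

\subsection*{The construction}
We enlarge a realised ring $B$ in steps. Before each step we adjoin $e^\gamma$, with germ $\exp\tilde\gamma$, for every purely infinite $\gamma\in B$, and repeat until there are none left to adjoin. This keeps $B$ realised, because monomials are compared through their logarithms. The step itself is provided by the next lemma.

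\begin{lem}\label{atoms}
Suppose that some explicit operation is unverified, or that $B$ has a Newton limit of depth less than $d$. Then there is an unverified operation, called an \textbf{atom}, whose value $\alpha$ and germ $\tilde\alpha$ are of one of the following two kinds.
\begin{enumerate}
\item \textbf{Dense.} For some $\Delta$ with $\Delta\cap B$ cofinal in $\Delta$, the operation is $\Delta$-tame and its arguments lie in $k_\Delta$. For every $\nf\in\Delta\cap B$ there is $b\in B$ with $|\tilde\alpha-\tilde b|\le\tilde\nf$ eventually.
\item \textbf{Long.} The operation is a node $h(x)$, and there are $\Delta\subsetneq\Delta^+$ such that $x\in k_\Delta$, the node is $\Delta^+$-tame, and $\log\Delta^+\subseteq\Oc_\Delta$. Among the cosets of $\Delta$ met by the values $\mf(x)$ of the monomials of $h$, there is no last one.
\end{enumerate}
If the atom is a node $h(\lambda+\eps)$, then the monomials and the proper truncations of $h$ are verified at $\lambda+\eps$, and so are all nodes with a shorter $\eps$.
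\end{lem}
\begin{proof}
Suppose first that one of $(1+\eps)^{-1}$, $e^\eps$, $\log(1+\eps)$ is unverified, with $\eps\prec1$ of least length. Let $\Delta$ be the convex group generated by the support of $\eps$. Taylor's formula at the proper truncations of $\eps$ shows that we have a dense atom. So we may assume that all inverses, exponentials and logarithms are verified.

Suppose next that a node $f(x)$ is unverified, where $x=\lambda+\eps$. Choose $\eps$ of least length, then $f$ of least rank, and then $f$ of least length. We have $\eps\ne0$. The monomials and the proper truncations of $f$ are verified at $x$, so $f$ has no last term. Call a \textbf{tail} a non-zero final segment of $f$ divided by its leading monomial. Every tail $h$ is unverified, while its monomials and its proper truncations are verified.

Let $\Gamma(h)$ be the convex group generated by the leading monomials of the $\mf(x)$, for $\mf$ in the support of $h$. Let $\Gamma_0$ be the convex group generated by $\lambda$ and the support of $\eps$.

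\textbf{Case 1: $\Gamma(h)\subseteq\Gamma_0$ for some tail.} Let $\eps_0$ be a proper truncation of $\eps$. Apply Fact~\ref{taylor}(2) with $\nf=T^{1/2}$. The Taylor polynomial of degree less than $n$ at $\lambda+\eps_0$ is verified, and it eventually approximates $h(x)$ within $\lambda(|\eps-\eps_0|/\lambda)^n$. These bounds are coinitial in $\Gamma_0$, so the atom is dense.

\textbf{Case 2: otherwise, and for some tail the $\mf(x)$ are coinitial in $\Gamma(h)$.} The truncations of $h$ show that the atom is dense, with $\Delta=\Gamma(h)$.

\textbf{Case 3: neither holds.} Each $\Gamma(h)$ strictly contains $\Gamma_0$ and is generated by a single $\mf(x)$, so tails have finite height. Take $h$ of least height, put $\Delta^+=\Gamma(h)$, and let $\Delta$ be generated by $\Gamma_0$ and $\log\mf(x)$. A tail $h_1$ with $\Gamma(h_1)\subseteq\Delta$ would have smaller height than $h$. Hence there is no last coset, and the atom is long.

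If all explicit operations are verified, take a Newton limit of depth less than $d$. It is a dense atom by Lemma~\ref{certificate}.
\end{proof}

In both cases, for each monomial $\nf$ of $\alpha$ there are $b\in B$ and a monomial $\nf'\prec\nf$ in $B$ with
\begin{equation}\label{approx}
|\tilde\alpha-\tilde b|\le\tilde\nf'\quad\text{eventually}.
\end{equation}
For a long atom, this is because each block of $h$ takes its value in one coset of $\Delta$. We say that the step \textbf{succeeds} if every polynomial relation of $\alpha$ over $B$ also holds for the germs.

\begin{lem}\label{splitting}
If~\eqref{approx} holds and the step succeeds, then $B[\alpha]$ is realised.
\end{lem}
\begin{proof}
Consider the $x\in B[\alpha]$ with the following property. Every segment of $x$ lies in $B[\alpha]$, and its germ is eventually bounded by a real multiple of the germ of its leading monomial. These $x$ include $\alpha$ and the elements of $B$. They are closed under sums, and under products by Fact~\ref{sums}. So $B[\alpha]$ is truncation closed, and each germ eventually has the sign of its leading term.
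\end{proof}

We iterate the steps, taking unions at limit stages. The process stops, since it only adds values of terms over the initial ring. If every step succeeds, we say that \textbf{the construction succeeds}. The final ring then satisfies the hypotheses of the next lemma.

\begin{lem}\label{verified}
Suppose that all explicit operations are verified in $B$, and that $B$ has no Newton limit of depth less than $d$. Then every term over $B$ that is eventually defined is verified. In particular, it eventually has the same sign as at $o$.
\end{lem}
\begin{proof}
Consider a root of $P$ with arguments in $B$. By Proposition~\ref{cut} in smaller depth, $P$ has constant sign on each cut of $B$ inside the interval. So its unique zero $\zeta$ lies in $B$. By induction on the depth, $P$ vanishes at $\tilde\zeta$, which eventually lies in the interval. Hence $\tilde\zeta$ is the root.
\end{proof}

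\subsection*{Starting at a cut}
Let $A$ be $0$-closed. We call its elements \textbf{constants}. A \textbf{cut} of $A$ is a maximal convex class of surreal numbers disjoint from $A$.

Call $\eta\notin A$ \textbf{immediate} if it has no last term and all its proper truncations lie in $A$. Call $\eta=\eta_0$ \textbf{nested} if for all $n$
\[ \eta_n=\varphi_n\pm\mf_n,\qquad \eta_{n+1}=\log\mf_n, \]
where $\varphi_n\in A$, and $\mf_n\notin A$ is an infinite monomial smaller than those of $\varphi_n$.

Up to a monotone change of variable by an exp-log term over $A$, every cut contains an immediate or a nested number. To see this, take $\zeta$ in the cut, and let $\varphi$ be the union of its truncations that lie in $A$. If $\varphi\notin A$, it is immediate and lies in the cut. Otherwise $\zeta-\varphi\sim r\mf$ with $\mf\notin A$, and the cut is the image of the cut of $\log\mf$ under $y\mapsto\varphi\pm e^y$. Repeat with $\log\mf$. If this never stops, T4 shows that we reach a nested number. If some $\eta_n$ is log-atomic, we change variable so that $\eta$ itself is.

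The \textbf{starting ring} $B_0$ is $A[\eta]$ in the immediate case and $A[\mf_n^{\pm1}:n\in\Nb]$ in the nested case. There is one exception: if $\eta$ is log-atomic and some $\ell_n(\eta)$ is a centre, it is $A[f(\eta):f\in\Fb]$. Every positive infinite element of $B_0$ has the level of a constant or, when $\eta$ is log-atomic, of some $\ell_n(\eta)$. The construction preserves this property, so it creates no new centres.

Suppose that $A$ is realised on a frame $Y$, with all explicit operations verified. The \textbf{interval frame} is $Y\times\No$, with base point $(o,\eta)$. Its filter is generated by the classes $\{(u,y):u\in V,\ \tilde c(u)<y<\tilde c'(u)\}$, where $V$ is in the filter of $Y$ and $c<\eta<c'$ lie in $A\cup\{\pm\infty\}$. Until Section~\ref{sec-omin}, $Y$ is a point unless we say otherwise. In that case the \textbf{cut frame} is the cut of $\eta$, with the trivial filter.

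\begin{lem}\label{start}
Sending $\eta$ to $y$ realises $B_0$ on the interval frame.
\end{lem}
\begin{proof}
In the immediate case $\eta$ satisfies~\eqref{approx}. By Lemma~\ref{splitting}, it suffices to show that $A$ is real closed, and for this it suffices to show that $A$ is henselian. Let $P\in A[X]$ have finite coefficients, with $P(0)\prec1\asymp P'(0)$, and suppose that its infinitesimal zero $\zeta$ is not in $A$. If $\zeta_0\in A$ is a truncation of $\zeta$, Newton's step from $\zeta_0$ lies in $A$ and agrees with $\zeta$ up to $O((\zeta-\zeta_0)^2)$. Hence the union $s$ of these truncations is not in $A$, and its support is coinitial in the convex group $\Delta$ that it generates. Then $s=\pi_\Delta\zeta$ is a simple zero of $\pi_\Delta P$. So it is a Newton limit, a contradiction.

In the other cases the new monomials are multiplicatively independent from those of $A$. So the homomorphism is well defined, and $B_0$ is truncation closed. It remains to compare monomials, which we do through their logarithms. The germs of $\mf_n$ and $\ell_n(\eta)$ are monotone functions of $y$, so they compare with constants as their values do. This decides the sign of a constant plus a linear combination of the $\mf_n$. It also decides the sign of a constant plus $\gamma(\eta)$, for purely infinite $\gamma\in\Fb$, since the two summands have different levels.
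\end{proof}

For a given $\Delta$, there may be a \textbf{residual variable} $t\in B_0\cap k_\Delta$. In the nested case it is the first $\mf_n$ in $\Delta$. In the immediate case it is a final segment of $\eta$ contained in one block, divided by its leading monomial. If $t$ exists, every element of $B_0\cap k_\Delta$ is a $\Delta$-tame term in $t$ over $A\cap k_\Delta$. If not, $B_0\cap k_\Delta\subseteq A$. In the nested case this is seen by taking logarithms of the monomials in $B_0\cap\Delta$.

\begin{lem}\label{residual}
At every stage and for every $\Delta$, the ring $B\cap k_\Delta$ is generated by $B_0\cap k_\Delta$ and by values of verified $\Delta$-tame operations, each applied to elements generated earlier. These operations are exponentials giving monomials, atoms, and tails of long atoms.
\end{lem}
\begin{proof}
A new monomial in $\Delta$ is the exponential of an earlier element of $k_\Delta$. Now consider an atom. If it is $\Delta$-tame with arguments in $k_\Delta$, then $B[\alpha]\cap k_\Delta=(B\cap k_\Delta)[\alpha]$. The same applies to a long atom having a tail $h_1$ with $\Gamma(h_1)\subseteq\Delta$, after replacing the atom by that tail; note that $\Gamma_0\subseteq\Gamma(h_1)$. In the remaining cases every block of $\alpha$ lies in $B$, so $B[\alpha]\cap k_\Delta=B\cap k_\Delta$.
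\end{proof}

We call the resulting $\Delta$-tame terms \textbf{residual}.

\section{Block expansions}

This section gives a criterion for a step to succeed. Fix a stage $B$ and its next atom $\alpha$. Fix $\Delta\subseteq\Delta^+$ such that the atom is $\Delta^+$-tame with arguments in $k_{\Delta^+}$. We allow $\Delta^+$ to consist of all monomials, and we allow the filter to be replaced by a finer one. The words unit, tiny, block and residual refer to $\Delta$.

Call \textbf{basic} the constants and the numbers $f(\lambda)$ for centres $\lambda$. Each block of a basic number has the form $ce^\gamma\gf$, where $c,\gamma\in k_\Delta$ are basic, and $\gf$ is a monomial whose logarithm has no term in $\Oc_\Delta$.

Similarly, let $f(x)$ be a node with $x\in k_\Delta$ and all $\log\mf(x)\in\Oc_\Delta$. Split $f=\sum_Jf_J$ according to the coset of $\mf(x)$, and let $\mf_J$ be the leading monomial of $f_J$. Then $f_J^{(k)}(x)=ce^\gamma$, where $c=(f_J^{(k)}/\mf_J)(x)$ and $\gamma=\log\mf_J(x)$ are tame nodes. In both cases we call $c$ and $\gamma$ the \textbf{residual factors}.

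\begin{defn}
A family of functions $u_i=c_ie^{\gamma_i}\gf_i$ on some $U$ is \textbf{admissible} if it satisfies the following conditions. We call the $c_ie^{\gamma_i}$ its \textbf{coefficients}.
\begin{enumerate}
\item[(A1)] The $c_i$ and $\gamma_i$ are polynomials in finitely many residual terms, and in the residual factors of finitely many basic numbers and nodes and of their derivatives. All of these are verified, except possibly the last block of $\alpha$ itself. The $\gf_i$ are monomials as above, and they generate a finitely generated group modulo the basic monomials.
\item[(A2)] The family is summable at every point of $U$.
\item[(A3)] There are functions $\mu_i$ on $U$ representing positive elements of $B$, with $u_i\preceq\mu_i$ on $U$, and with $\mu_i/(e^{\gamma_i}\gf_i)$ a unit at $o$. In every sequence of distinct indices, some $i$ is followed by some $j$ such that $\mu_j\preceq\mu_i$ on $U$ and $\mu_j/\mu_i$ is tiny at $o$.
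\end{enumerate}
A germ is admissible if it is the sum of an admissible family.
\end{defn}

\begin{lem}\label{expansion}
Assume the following.
\begin{enumerate}
\item[(E1)] Either $\eta$ is nested or there is a residual variable. Constants outside $k_\Delta$ are realised by constant functions, and numbers $f(\lambda)$ outside $k_\Delta$ by $f(\tilde\lambda)$.
\item[(E2)] Tiny elements of $B$ are eventually infinitesimal. Every $\Delta^+$-tame node $f(x)$ with centre $\lambda$ and verified monomials satisfies one of the following two conditions, for all monomials $\mf$ of $f$.
\begin{enumerate}
\item[(i)] $\lambda\notin\Delta$ and $\log\mf\prec T^{1/2}$.
\item[(ii)] $\lambda\in\Delta$ and $\log\mf(x)\in\Oc_\Delta$. Moreover, for each tiny $\wf\in B$ there is a $U$, independent of $\mf$, on which $\df_\mf(\tilde x)\tilde\wf\prec1$.
\end{enumerate}
\item[(E3)] For each admissible family there is a $U$ such that every finite sum of its coefficients that vanishes at $o$ vanishes on $U$.
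\end{enumerate}
Then every polynomial relation of $\alpha$ over $B\cap k_{\Delta^+}$ holds for the germs.
\end{lem}
\begin{proof}
\textbf{Cancellation.} Take an admissible family. Shrink $U$ so that any $\gf_i$ that are equal at $o$ are equal on $U$; by (A1) this requires only finitely many relations. By (A3), finitely many $u_i$ belong to each coset of $\Delta$. Their sum is a monomial $\gf$ times a finite sum of coefficients, and its value at $o$ is the corresponding block of the total. By (E3), all such sums that vanish at $o$ vanish on one $U$, so we may delete them.

It follows that an admissible germ that vanishes at $o$ is zero. So it suffices to show that $\tilde\alpha$ and the germs of $B\cap k_{\Delta^+}$ are admissible.

It also follows that an admissible germ with value $b\neq0$ has a family in which every $\mu_i(o)/b$ lies in $\Oc_\Delta$. By (A3), finitely many $\mu_i$ dominate the others on $U$. So if $b$ is tiny, all the $\mu_i$ are tiny at $o$ and infinitesimal on one $U$. We call such a family \emph{small}.

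\textbf{Closure properties.} Admissible germs are closed under sums and products. Power series with real coefficients in the members of a small family are admissible. So is $\sum_iu_i\delta^{n_i}$, when $(u_i)$ is admissible and $\delta$ is the sum of a small family. Here (A2) is Fact~\ref{sums}, and (A3) is Higman's lemma~\cite{Hig}.

Basic numbers are admissible, with the leading monomials of their blocks as the $\mu_i$. A monomial of $B$ is a single member $e^\gamma\gf$, by Lemma~\ref{residual}. With (E1), this covers $B_0$. By Lemma~\ref{residual} for $\Delta^+$, it remains to treat atoms and tails whose arguments are admissible. Those that are $\Delta$-tame with arguments in $k_\Delta$ are single members.

\textbf{Explicit atoms.} Write $\eps=\eps_0+\delta$, where $\eps_0=\pi_\Delta\eps$ is residual and $\delta$ is the sum of a small family. For $e^\eps$, $(1+\eps)^{-1}$ and $\log(1+\eps)$, use the Taylor series at $\eps_0$.

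Consider a node $f(\lambda+\eps)$ as in (ii), and put $x_0=\lambda+\eps_0$. If $\delta=0$, the node is the sum of its blocks. Otherwise let $\wf$ be the square root of the leading monomial of $\delta$. By Fact~\ref{taylor}(3), eventually
\[ f(x_0+\delta)=\sum_{J,k}\frac{f_J^{(k)}(x_0)\,\wf^k}{k!}\Bigl(\frac{\delta}{\wf}\Bigr)^k. \]
The family $(f_J^{(k)}(x_0)\wf^k/k!)$ is admissible. By~\eqref{derivatives} and (ii), we can take $\mu_{J,k}=(\mf_J\df_{\mf_J}^k)(x_0)\wf^k$, using the product ordering on the pairs $(J,k)$. The residual factors are verified as (A1) requires, by the last sentence of Lemma~\ref{atoms}.

For a node as in (i), we have $\mf^\dagger\prec T^{-1/2}$, and
\[ f(\lambda+\eps)=\sum_k\frac{f^{(k)}(\lambda)\lambda^{k/4}}{k!}\,\bigl(\eps\lambda^{-1/4}\bigr)^k . \]
The family $(f^{(k)}T^{k/3})$ is summable by Fact~\ref{taylor}(3), and $\lambda^{-1/12}$ is tiny. So the blocks of the $f^{(k)}(\lambda)\lambda^{k/4}$ satisfy (A3), and the node is admissible.

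\textbf{Newton limits.} Let the atom be dense for $\Delta'\supsetneq\Delta$. Its value and the values of its inner roots form a solution $\xi$ of a square system $G=0$ of explicit $\Delta'$-tame equations, with invertible Jacobian. Choose a small $\rf\in\Delta'\cap B$, and then a tuple $b$ in $B\cap k_{\Delta'}$ that is much closer to $\xi$ than $\rf$.

Expand the operations in $G(b+\rf Z)$ one after the other, carrying the indeterminates $Z$ along. For nodes, use the two formulas above with the new increment added to $\delta$ or to $\eps$. For $\exp$, $\log$ and inverses, use the Taylor series at the unperturbed argument. All nodes with arguments in $B$ are verified at this stage. We obtain, on some $U$ and for all infinitesimal $Z$,
\[ G(b+\rf Z)=G(b)+\rf\,dG(b)Z+\sum_{|\nu_i|\ge2}u_iZ^{\nu_i}, \]
with $(u_i)$ admissible. At $o$, each $\mu_i$ lies in $\cf\rf^2\Oc_\Delta$. Here $\cf\in\Delta'$ depends only on the sizes of the quantities occurring in $G$ at $\xi$, and not on $b$ or $\rf$.

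Multiplying by $(\rf\,dG(b))^{-1}$ turns the system into $Z=\sum v_iZ^{\nu_i}$, with $(v_i)$ small. Iteration solves this by a power series in the $v_i$ with integer coefficients, which is admissible and infinitesimal on some $U$. Thus $b+\rf Z$ solves $G=0$ and eventually lies in the certified intervals. By uniqueness, its first coordinate is $\tilde\alpha$.
\end{proof}

\section{Constancy on cuts}

\begin{prop}\label{cut}
Let $A$ be $d$-closed. Then the construction succeeds on the cut frame of every cut of $A$. Hence a term over $A$ that is defined on a cut has constant sign on it.
\end{prop}
\begin{proof}
The second statement follows from the first by Lemma~\ref{verified}. Note that an inequality in $B$ now holds at every point of the cut.

Let $\alpha$ be an atom, with the groups of Lemma~\ref{atoms}. Put $\Delta^+=\Delta$ if it is dense. Taking a $\Delta^+$-block of the coefficients turns a non-zero relation of $\alpha$ into one over $B\cap k_{\Delta^+}$, of no larger degree. So it suffices to treat one relation $P(\alpha)=0$ of least degree, with coefficients in $k_{\Delta^+}$. Every other relation becomes a multiple of it after multiplication by a non-zero element of $B$.

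There is a residual variable $t$ for $\Delta$. Otherwise $B\cap k_\Delta\subseteq A$, by Lemma~\ref{residual} and because $A$ is $d$-closed. The arguments of the atom would then be constants, and the atom would be verified.

\textbf{Long atoms.} We apply Lemma~\ref{expansion}. Condition (E1) is clear. Condition (E2) holds because $\log\Delta^+\subseteq\Oc_\Delta$ and the filter is trivial. Since $\alpha$ has no last block, all coefficients are germs of elements of $B$, and this gives (E3).

\textbf{Dense atoms.} By Lemma~\ref{residual}, $P(\alpha)$ is a $\Delta$-tame term $\tau(t)$ over $A\cap k_\Delta$. We use $t$ as the coordinate on the cut, and write $\hat t$ for the base point.

Suppose first that $\eta$ is immediate and that the support of $\hat t$ is coinitial in $\Delta$. Then $\hat t$ lies in the closure of $A\cap k_\Delta$. So does all of $B\cap k_\Delta$, by Lemmas~\ref{residual} and~\ref{tame}(2). Since $\hat t$ is not a Newton limit over $A$, all derivatives of $\tau$ vanish at $\hat t$. Every point of the cut differs from $\hat t$ by a tiny amount, so $\tau=0$ on the cut by Lemma~\ref{tame}(1).

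In all other cases there is $\nf_0\in\Delta\cap B$ such that the cut contains the interval of radius $\tilde\nf_0(t)$ around each of its points $t$. Take $\nf_0=1$ in the nested case, and $\nf_0$ below the support of $\hat t$ in the immediate case.

For $t$ in the cut, let $\Delta_t$ be the convex group generated by the leading monomials of the $\tilde\nf(t)$, for $\nf\in\Delta\cap B$. Write $\pi_t=\pi_{\Delta_t}$. The residual terms and $\tau$ are $\Delta_t$-tame at $t$, with parameters in $k_{\Delta_t}$. Indeed, their tameness is witnessed by inequalities in $B$; for roots these are the inequalities of Lemma~\ref{certificate}. As the atom is dense, $\tau(t)$ is $\Delta_t$-tiny. Lemma~\ref{tame}(1) therefore gives
\begin{equation}\label{residuezero}
\tau(\pi_tt)=0\qquad\text{for every $t$ in the cut.}
\end{equation}

Fix $t$, and let $t'=t+\rf$ with $\rf\in\Delta_t$ arbitrarily small. We claim that $\rf$ is not $\Delta_{t'}$-tiny. If it were, Lemma~\ref{tame}(1) at $t'$ would give $\tilde\nf(t)\sim\tilde\nf(t')$ for all $\nf\in\Delta\cap B$. Then $\Delta_{t'}=\Delta_t$, a contradiction.

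Hence $\pi_{t'}t'-\pi_tt\sim\rf$. By~\eqref{residuezero}, $\tau$ has zeros at all these distances from $\pi_tt$. By Lemma~\ref{tame}(2), all derivatives of $\tau$ vanish at $\pi_tt$. By Lemma~\ref{tame}(1), $\tau(t)=0$.
\end{proof}

\section{Proof of the identity theorem}\label{sec-identity}

We now consider \textbf{finite charts}. These have finitely many centres, each of which is a constant or a function $\ell_n(y)$ of the variable. If the second kind occurs, we call the chart \textbf{moving}, and we also allow $f(y)$ for every $f\in\Fb$; such nodes lie in the starting ring and are treated as basic. We run the construction for a moving chart only at cuts with $\eta$ large and log-atomic.

Order the finite charts lexicographically. Non-moving charts come first; then we compare the number of infinite heights, the sum of the finite heights, and the number of centres.

\begin{prop}\label{nested}
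Let $\Cc$ be a finite chart. Let $K$ be a closed field containing its constant centres and a positive infinite monomial $a_0$ that is not large. Then the construction for $\Cc$ succeeds on the interval frame of every nested $\eta$ over $K$.
\end{prop}

\begin{lem}\label{patching}
If Proposition~\ref{nested} holds for $\Cc$ and all smaller charts, then Theorem~\ref{identity} holds for the terms allowed by $\Cc$. If it holds for all finite charts, then Theorem~\ref{identity} holds for all terms.
\end{lem}
\begin{proof}
Let $\tau$ be defined on a closed interval. Take closed fields $K_0\subseteq K_1\subseteq\cdots$ such that $K_0$ contains $a_0$ and all the data, and $K_{n+1}$ contains every series whose monomials lie in $K_n$. Put $K=\bigcup_nK_n$. We claim that each cut of $K$ inside the interval lies in an interval over $K$ on which $\tau$ has constant sign.

Suppose that the cut is immediate, after a change of variable defined over some $K_n$. Some monomial of $\eta$ is not in $K_n$. So the cut of $\eta$ over $K_n$ contains an interval over $K$ around $\eta$, and Proposition~\ref{cut} applies.

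Suppose that the cut is nested. If $\Cc$ is not moving, use Proposition~\ref{nested} and Lemma~\ref{verified}. The same applies if $\Cc$ is moving and the original cut contains a log-atomic number. In the remaining case, Fact~\ref{surreal} gives $n$ and a log-atomic $\lambda\in K$ with $|\ell_n(y)-\lambda|<1$ near the cut. Taking logarithms of the arguments of the nodes, we can rewrite $\tau$ there in a non-moving chart.

For a general term, let $B$ be the union of the final rings for all finite charts that can be used at $\eta$. By Lemma~\ref{verified}, these rings form a directed family with compatible germs. All nodes are verified in $B$, because its large log-atomic elements are constants or numbers $\ell_n(\eta)$. A Newton limit of depth less than $d$ would be the value of a certified term in some finite chart, so there is none. Thus Lemma~\ref{verified} applies to $B$ and the full chart. This proves the claim.

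The space of cuts and points of $K$ is compact. So there is a finite partition of the interval into points and open intervals on which $\tau$ has constant sign. At any point, $\tau$ is tame for a large enough $\Delta$, so it is locally given by its Taylor series. Hence it changes sign only at zeros. Moreover, if it vanishes on one side of a point, it vanishes on both sides. The theorem follows.
\end{proof}

We prove Proposition~\ref{nested} by induction on the chart. For the empty chart, the terms are definable in the o-minimal structure $(\No,\exp)$~\cite{Wil,DE}. The last paragraph of the proof above gives Theorem~\ref{identity} for them, and the proposition then follows from Proposition~\ref{cut}.

Let $\Cc$ be non-empty. We treat the two sides of the cut separately. So each $U$ now consists of the cut and the points on one fixed side of it, up to an element of $K$. By Proposition~\ref{cut} and the inductive hypothesis, we have the following principle.
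\begin{itemize}
\item[$(*)$] If a term over $K$ in a smaller chart is defined on $U$ and vanishes at $\eta$, or at infinitely many points of a closed subinterval of $U$, then it vanishes on $U$.
\end{itemize}

\subsection*{Choosing the blocks}
Suppose that some centre has infinite height. Let $C$ be the highest exp-class containing the value at $\eta$ of such a centre, and fix one such centre $\lambda_0$ with value in $C$.

Call our side \textbf{merged} if $\eta$ is log-atomic, its exp-class $C_\eta$ does not meet $K$, and the points of some $U$ outside the cut form a non-empty subclass of a single exp-class $C'$. If the side is merged and $C$ is the lower of $C'$ and $C_\eta$, let $C^*$ be the higher of the two. In all other cases let $C^*=C$. Put $\Delta^*=\Delta_{C^*}$.

\begin{lem}\label{separation}
If $\wf\in B$ is positive and $\Delta^*$-tiny, then at every point of some $U$ the value of $1/\tilde\wf$ lies in a higher exp-class than every centre of infinite height.
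\end{lem}
\begin{proof}
We have $1/\wf\ge\mu$ for a log-atomic $\mu$ above $C^*$, which is a constant or some $\ell_n(\eta)$. It suffices to compare $\tilde\mu$ with $\tilde\lambda_0$. The conclusion is clear if both exp-classes meet $K$. Otherwise one of them is $C_\eta$. If the conclusion fails on every $U$, then the side is merged and the other one is $C'$. This gives $\mu\in C^*$, a contradiction.
\end{proof}

Call $\ell_{-h}(\lambda)$ the \textbf{top} of a centre $\lambda$ of finite height $h\ge1$, evaluated at $\eta$. We apply Lemma~\ref{expansion}, with $\Delta^+$ consisting of all monomials and $\Delta$ chosen as follows.
\begin{enumerate}
\item[(a)] If all heights are $0$, let $\Delta$ be the convex group generated by $a_0$.
\item[(b)] If there is a top above $C^*$, or if there are tops and no infinite heights, let $\Delta$ be the group below the level of the largest top.
\item[(c)] Otherwise, let $\Delta=\Delta^*$.
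\end{enumerate}

Condition (E1) is clear, and we check (E2). Tiny elements are eventually infinitesimal, because $\Delta$ contains an infinite constant. Centres outside $\Delta$ have height $0$, so their nodes satisfy (i). Nodes at centres of infinite height satisfy (ii) by Lemma~\ref{separation}.

Consider a node $f(x)$ at a centre in $\Delta$ of finite height $h$. For every $n$, each $\df_\mf$ is dominated by the series $\ell_{-h-n}(\ell_n(T)/2)$. These series are coinitial in the level of $\ell_{-h}(T)$. So for tiny $\wf$, one of them takes a value at $x$ less than $1/|\wf|$. This inequality in $B$ holds eventually, which gives (ii).

In case (a) the coefficients contain no nodes. In case (b), a tame node at a centre whose top is largest has smaller height than that centre. So in both cases the coefficients are terms in a smaller chart. By (A1) they are all defined on one $U$, since a node at a large argument is always defined. Thus $(*)$ gives (E3). The next lemma completes the proof of Proposition~\ref{nested}.

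\subsection*{Centres of infinite height}

\begin{lem}\label{infinite}
Condition \textup{(E3)} holds in case \textup{(c)}.
\end{lem}
\begin{proof}
If there is no residual variable, the coefficients are constant and there is nothing to prove. Otherwise, change variable so that $\eta\in\Delta^*$, and discard the centres outside $\Delta^*$. We work over $K^*=K\cap k_{\Delta^*}$, which contains all the parameters of the coefficients.

\textbf{The truncated frame.} Let $\Delta_N$ be the group below the level of $\ell_{-N}(\lambda_0)$, evaluated at $\eta$. For a term $\tau$ over $K^*$, define $\tau_N$ by two changes.
\begin{itemize}
\item From each node whose centre $\lambda$ lies in $C$, delete the monomials $\mf$ for which $\mf(\lambda)$ is $\Delta_N$-tiny. If $\eta\in C$, do the same to the nodes $f(y)$.
\item If $C$ meets $K$, apply $\pi_{\Delta_N}$ to the parameters. In this case $K^*\subseteq k_{\Delta_C}$.
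\end{itemize}
Then $\tau_N$ belongs to a smaller chart, since fewer heights are infinite.

The truncated frame consists of the pairs $(y,N)$ and the point $o$. Its filter is generated by the classes $(U\times[N_0,\infty))\cup\{o\}$. At $(y,N)$ we interpret each constant and node by its truncation.

The construction applies unchanged to this frame. For any finitely many series and all large $N$, truncation preserves sums, products, derivatives, leading terms and monomials, and Fact~\ref{taylor} applies to the truncated series. Nothing else about nodes was used in Lemmas~\ref{certificate}--\ref{residual} and~\ref{expansion}.

\textbf{The construction succeeds on the truncated frame.} We prove this also for the charts obtained by lowering finite heights, by induction on the sum of the finite heights. Let $\tau$ be a relation arising at some step. It is defined on some $U\times[N_0,\infty)$. By $(*)$, it suffices to show that $\tau_N(\eta)=0$ for all large $N$.

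For this we apply Lemma~\ref{expansion} to the finer filter generated by the sets $(\{\eta\}\times[N_0,\infty))\cup\{o\}$. There are two cases.
\begin{enumerate}
\item[(I)] If no top lies above $C$, take $\Delta=\Delta_C$, and put $y_1=\eta$.
\item[(II)] Otherwise, take for $\Delta$ the group below the level of the largest top. Here $C^*\neq C$, so the side is merged. Let $y_1$ range over the points $y_0+\theta$, where $\theta\in[0,1]$ is real and $y_0\in K^*$ is a monomial in $U$, outside the cut and well inside $U$.
\end{enumerate}
Condition (E1) holds because only elements of $k_\Delta$ are truncated. Condition (E2) is checked as before; for centres of infinite height it is immediate, since we only evaluate at $\eta$.

For (E3), fix an admissible family. Its coefficients are all defined on one $U\times[N_0,\infty)$, by (A1). Let $\Gamma_N$ be the group below the level of $\ell_{-N}(\tilde\lambda_0(y_1))$. We claim that, after increasing $N_0$, every finite sum $\sigma$ of coefficients satisfies
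\begin{equation}\label{descent}
\sigma_N(y_1)=\pi_{\Gamma_N}\bigl(\sigma_{N'}(y_1)\bigr)\qquad\text{for all }N'\ge N\ge N_0 .
\end{equation}
In case (I) we include $N'=\infty$, meaning the value at $o$.

By Lemma~\ref{tame}(3), the claim only requires one level at $y_1$ that bounds all the quantities occurring in the coefficients, other than the monomials subject to truncation. We go through the list in (A1). Every element of $B$ is bounded by an iterated exponential of a constant or of $\eta$, and this deals with the finitely many residual terms. The derivatives of finitely many nodes are controlled by~\eqref{derivatives}. Finally, a number or node with infinitely many blocks is not truncated. In case (I), the monomials of its residual factors lie below $C$. In case (II), they lie below the level defining $\Delta$, which at $y_1$ is bounded by a level of $C'$. This proves~\eqref{descent}.

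Suppose that $\sigma$ vanishes at $o$. In case (I), equation~\eqref{descent} gives $\sigma_N(\eta)=0$ for all $N\ge N_0$. In case (II), $\sigma$ belongs to a chart with a smaller sum of finite heights. By induction, Lemma~\ref{verified} and $(*)$, the term $\sigma_{N'}$ vanishes on $U$ for all large $N'$. By~\eqref{descent}, $\sigma_N$ vanishes at every $y_1$, for all $N\ge N_0$. By $(*)$ it vanishes on $U$, and in particular at $\eta$. In both cases $N_0$ does not depend on $\sigma$. So (E3) holds, and the construction succeeds.

\textbf{Passing to the limit.} Now take an admissible family in case (c), on the original frame. Its finitely many residual terms are eventually defined on the truncated frame, because their roots are certified by inequalities that hold at $o$. So there is one $U$ with the following property: if a finite sum $\sigma$ of coefficients vanishes at $\eta$, then $\sigma_N$ vanishes on $U$ for all large $N$. This follows from Lemma~\ref{verified} and $(*)$. Shrink $U$ so that $\sigma$ itself is defined there. By Proposition~\ref{cut}, $\sigma$ vanishes on the cut.

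Let $y\in U$ lie outside the cut, and let $\Gamma$ be the group generated by the exp-class of $\tilde\lambda_0(y)$. By the definition of $C^*$, we may choose $U$ so that the finitely many residual terms and nodes of (A1) are $\Gamma$-tame at every such $y$. So are the derivatives of these nodes. Moreover, $\sigma$ is a polynomial in such terms and their exponentials, with constant coefficients.

By Lemma~\ref{tame}(1), each $\Gamma$-block of one of these terms is a polynomial in the blocks of $y$ and of the parameters. The coefficients of this polynomial are derivatives of the term, evaluated at the images of $y$ and the parameters under $\pi_\Gamma$. The truncated term is given by the same polynomial in its own derivatives, since parameters are truncated only when they lie in $k_\Gamma$. By Lemma~\ref{tame}(3), these derivatives converge in $k_\Gamma$ to the original ones as $N\to\infty$.

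So each block of $\sigma_N(y)=0$ converges to the corresponding block of $\sigma(y)$. Hence $\sigma(y)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{identity}]
Proposition~\ref{nested} and Lemma~\ref{patching} give the theorem in depth $d$. Together with Proposition~\ref{cut}, this completes the induction on $d$.
\end{proof}

\section{Proof of o-minimality}\label{sec-omin}

We now use the full chart and terms of all depths. By Proposition~\ref{cut}, a field that is $d$-closed for every $d$ is closed. So when the construction succeeds, it ends with a closed field.

Let $I$ be a set with an ultrafilter. Make $I\cup\{o\}$ into a frame by adding $o$ to each member of the ultrafilter. Call a realisation of a closed field $A$ on this frame \textbf{ample} if all explicit operations are verified, $\tilde a$ is constant, and more than $|I|+\aleph_0$ elements of $A\cap(0,1)$ have constant germs.

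\begin{lem}\label{extension}
Given an ample realisation of $A$ and a function $z\colon I\to\No$, the realisation extends to an ample realisation of a closed field containing an element $\zeta$ with $\tilde\zeta=z$ almost everywhere on $I$. If $z$ is not the germ of an element of $A$, then $\zeta$ can be chosen to depend only on the cut of $A$ determined by $z$.
\end{lem}
\begin{proof}
We may assume that $z$ determines a cut of $A$. After a change of variable, choose an immediate or nested $\eta$ in it. Run the construction on the interval frame over $Y=I\cup\{o\}$. It suffices to show that it succeeds, since we can then restrict along $i\mapsto(i,z(i))$.

A relation arising at some step is a term $\tau(y)$ over $A$. For $i=o$ and for almost all $i\in I$, it gives a term $\tau_i$ defined on an interval $(\tilde c(i),\tilde c'(i))$. The term $\tau_o$ vanishes at $\eta$. So it vanishes on the cut by Proposition~\ref{cut}, and on $(c,c')$ by Theorem~\ref{identity}.

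Choose $b<b'$ in $A\cap(c,c')$. By Theorem~\ref{identity}, each $\tau_i$ that is not identically zero vanishes at $\tilde b(i)+\theta(\tilde b'(i)-\tilde b(i))$ for only finitely many $\theta\in(0,1)$. As the realisation is ample, some $\theta\in A\cap(0,1)$ with constant germ avoids all these values, for all $i$ at once.

The equation $\tau_o(b+\theta(b'-b))=0$ holds in $A$. By Lemma~\ref{verified}, the corresponding equation holds at almost all $i$. By the choice of $\theta$, almost all $\tau_i$ are identically zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{omin}]
It suffices to treat the language with $\exp$ and the functions $f|_{[a,+\infty)}$ for $f\in\Fb$, since $a$ and $\Fb$ are arbitrary. We prove the following statement by induction on a formula $\phi$.
\begin{itemize}
\item[$(\dagger)$] For every ample realisation of a closed field $A$, and every tuple $c$ in $A$, the statement $\phi(c)$ holds in $\No$ if and only if $\phi(\tilde c(i))$ holds in $\No$ for almost all $i$.
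\end{itemize}
Atomic formulas and Boolean combinations are clear. Assume $(\dagger)$ for $\phi(x,z)$. We first show that, for $c$ in a closed field $A$, the class $\phi(c,\No)$ is a finite union of points of $A$ and intervals with endpoints in $A\cup\{\pm\infty\}$.

Fix a cut of $A$. Apply Lemma~\ref{extension} with $I$ a single point and $A$ realised by constants. By $(\dagger)$, the formula $\phi(c,z)$ has the same truth value at all points $z$ of the cut.

Suppose that every interval $J$ over $A$ around the cut contains a point $z(J)$ with the opposite truth value. Let $I$ be the set of these intervals, with an ultrafilter containing $\{J':J'\subseteq J\}$ for each $J$. Realise by constants a closed field $A'\supseteq A$ large enough for the realisation to be ample. Lemma~\ref{extension} gives a number $\zeta$ with germ $z$. Then $\zeta$ lies in the cut, and by $(\dagger)$ it has the opposite truth value. This is a contradiction.

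So the truth value is constant on an interval over $A$ around each cut. Compactness of the space of cuts and points of $A$ gives the required description of $\phi(c,\No)$.

In particular, if $\exists z\,\phi(c,z)$ holds, then it has a witness in $A$. This gives one direction of $(\dagger)$ for $\exists z\,\phi$. For the other, choose a witness $z(i)$ for almost every $i$, and apply Lemma~\ref{extension}.

Thus $(\dagger)$ holds for all formulas. Every tuple lies in a closed field, so every definable subclass of $\No$ is a finite union of points and intervals.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{elementary}]
Take $a\in\Ub$. The last proof shows that every non-empty class definable over a closed field $A$ meets $A$. So closed fields are elementary substructures.

The field $\Ub$ is closed under nodes, by induction on $\ER$. It contains every Newton limit over any of its subfields, because such a limit is a sum of real multiples of monomials of $\Ub$. Start from a subset of $\Ub$, and close it repeatedly under truncation, the explicit operations and Newton limits. This process stays inside $\Ub$. It also stays inside any closed field containing the subset, so it stops, and the result is closed. Hence $\Ub$ is a directed union of elementary substructures of $\No$.
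\end{proof}

\end{document}
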